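\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\reals{{\mathbb R}}
\def\cplx{{\mathbb C}}
\def\Sf{{\mathcal S}}
\def\B{{\mathcal B}}
\def\eps{\varepsilon}

\title{On lenses in arrangements of hypersurfaces\\ and related incidence problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend lens cutting from plane curves to real algebraic hypersurfaces in every dimension.
As a consequence, $m$ points and $n$ bounded-degree hypersurfaces in $\reals^d$, with no
$K_{s,s}$ in their incidence graph, have
$O\big(m^{\frac{2d-2}{2d-1}+\eps}n^{\frac{d}{2d-1}}+n^{d-c}+m\big)$ incidences, where $c>0$
depends only on $d$. The exponents are independent of the degree and of $s$, and for $s\ge d$ and
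$m\ge n^{d-c}$ the bound is tight up to the factor $m^\eps$. We deduce that the Zarankiewicz
bound of Fox, Pach, Sheffer, Suk and Zahl can be improved by a power for all graphs defined by
polynomial equations in $\reals^d\times\reals^e$, for $d,e\ge2$, except in the
Szemer\'edi--Trotter case $d=e=2$.
\end{abstract}

\section{Introduction}

Let $\Sf$ be a family of $n$ \emph{hypersurfaces} in $\reals^d$, $d\ge 2$, by which we mean real
zero sets $Z(F)$ of nonzero square-free polynomials of degree at most a constant $E$.
Repetitions are allowed. A point of $Z(F)$ is \emph{regular} if $\nabla F\ne0$ there.
A \emph{lens} consists of $d$ members $S_1,\dots,S_d$ of $\Sf$, two distinct isolated points
$p,p'$ of $S_1\cap\dots\cap S_d$, called its \emph{vertices}, and, for each $i$, a path from $p$ to
$p'$ through regular points of $S_i$. A polynomial \emph{cuts} the lens if it vanishes somewhere on
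one of these $d$ paths. Hyperplanes form no lenses, so cutting lenses makes $\Sf$ resemble a
family of hyperplanes.

In the plane this idea goes back to Tamaki and Tokuyama~\cite{TT}. The work in
\cite{ArS,ANPPSS,MT,JJMT} showed that $O(n^{3/2})$ cut points destroy all the lenses of $n$ circles,
and Chan and Zheng~\cite{CZ} recently lowered the exponent to $13/9+\eps$. Ezra, Raz, Sharir and
Zahl~\cite{ERSZ} bounded the number of lenses shared by many circles, and asked how far such
results extend beyond circles. For arbitrary bounded-degree plane curves, Sharir and Zahl~\cite{SZ}
proved that $n^{3/2}\log^{O(1)}n$ cuts suffice. Hence $m$ points and $n$ distinct irreducible
curves have $O(m^{2/3}n^{2/3}+n^{3/2}\log^{O(1)}n+m)$ incidences, however many parameters the
curves have. Zahl~\cite{Zahl} cut \emph{circles} in $\reals^3$, and thereby broke the $n^{3/2}$
barrier for unit distances in three dimensions. To our knowledge, no analogous theory has been
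available for surfaces. Our first result supplies one, in all dimensions.

\begin{theorem}\label{thm:cut}
For each $d\ge2$ there is $b=b(d)\ge1$ with the following property. For any family of $n$
hypersurfaces in $\reals^d$ and any $0<\eta<1$, there are a nonzero polynomial $g$ of degree
$O(\eta^{-b})$ and a set $X$ of $O(\eta n^d)$ points, such that every lens is cut by $g$ or has a
vertex in $X$.
\end{theorem}

Fox, Pach, Sheffer, Suk and Zahl~\cite{FPSSZ} showed that if any $s$ of $m$ given points lie on
$O(1)$ common members of $\Sf$, then there are
$O\big(m^{\frac{(d-1)s}{ds-1}+\eps}n^{\frac{d(s-1)}{ds-1}}+m+n\big)$ incidences. This deteriorates
as $s$ grows. Theorem~\ref{thm:cut} lets us keep the exponents of the case $s=2$, at the price of
an additive term, just as in the plane.

\begin{theorem}\label{thm:inc}
For each $d\ge2$ there is $c=c(d)>0$ with the following property. Let $P$ be a set of $m$ points
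and $\Sf$ a family of $n$ hypersurfaces in $\reals^d$, whose incidence graph contains no $K_{s,s}$.
Then, for every $\eps>0$,
\[
I(P,\Sf)=O\Big(m^{\frac{2d-2}{2d-1}+\eps}\,n^{\frac{d}{2d-1}}+n^{d-c}+m\Big).
\]
\end{theorem}

An \emph{algebraic graph} is a bipartite graph on finite sets $P\subset\reals^d$ and
$Q\subset\reals^e$, in which $pq$ is an edge when $\Phi(p,q)=0$, for a polynomial $\Phi$ of degree
at most $E$. (Several equations can be combined into a sum of squares.) By \cite{FPSSZ}, a
$K_{s,s}$-free graph of this kind, with $|P|=m$ and $|Q|=n$, has $O(m^\eps B+m+n)$ edges, where
\[
B=m^{\frac{e(d-1)}{de-1}}\,n^{\frac{d(e-1)}{de-1}} .
\]
For $d=e=2$, points and lines attain these exponents. We show that in every other case
they cannot be attained anywhere in the interior of the range in which $B$ dominates.

\begin{theorem}\label{thm:zar}
Let $d,e\ge2$, with $(d,e)\ne(2,2)$. There is $\delta=\delta(d,e)>0$ such that every
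$K_{s,s}$-free algebraic graph as above has
\[
O\big((mn)^\eps\,B^{1-\delta}(m+n)^{\delta}+m+n\big)
\]
edges, for every $\eps>0$. If $e\ge3$, then $\delta$ can be taken to depend on $d$ alone.
\end{theorem}

The proof of Theorem~\ref{thm:cut} has two main steps, both in Section~\ref{sec:trans}. First we
arrange that a typical intersection curve of $d-1$ hypersurfaces meets a local sheet of one more
hypersurface only once. This combines a tangent lifting, in the spirit of \cite{ESZ,SZ,Zahl}, with
the argument behind Khovanskii's version of Rolle's theorem~\cite{Kh}. For $d\ge3$ that is not
enough, because the two vertices of a lens may lie on different branches of the curve. The second
step uses two \emph{other} lenses on the same branches to close a loop. The loop forces the
vertices to be connected within $S_1\cap S_2$, then within $S_1\cap S_2\cap S_3$, and so on.
Section~\ref{sec:general} removes a transversality assumption, and Section~\ref{sec:inc} derives
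Theorems~\ref{thm:inc} and~\ref{thm:zar}.

\medskip
\noindent\emph{Remarks.}\\
1. For $s\ge d$ and $m\ge n^{d-c}$, Theorem~\ref{thm:inc} is tight up to the factor $m^\eps$; see
Section~\ref{sec:planes}.

\medskip
\noindent 2. For $m=n$ and $d=e\ge3$, Theorem~\ref{thm:zar} gives
$O(n^{2d/(d+1)-\delta'})$ edges, with $\delta'=\delta'(d)>0$. Thus the exponent $3/2$ can be beaten for
every $K_{s,s}$-free algebraic graph in $\reals^3\times\reals^3$, and not only for unit distances.
The theorem also improves the exponent $8/5$ of \cite{FPSSZ} for $K_{s,s}$-free unit distance graphs
in $\reals^4$.

\medskip
\noindent 3. The saving appears to be new even for hyperplanes, for which the known bound is
$O((mn)^{d/(d+1)}+m+n)$ \cite{BK,ApS}. That case does not require Theorem~\ref{thm:cut}, and
yields explicit exponents, such as $n^{25/17+\eps}$ for $n$ points and $n$ planes in $\reals^3$
(Theorem~\ref{thm:planes}).

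\section{Preliminaries: Partitions and decompositions}\label{sec:prelim}

Implied constants may depend on the dimensions and on $E$, $s$ and $\eps$. The \emph{cells} of a
nonzero polynomial $f$ in $k$ variables are the connected components of
$\reals^k\setminus Z(f)$. We use three published results.

\begin{theorem}[Guth and Katz \cite{GK} for $j=0$; Guth \cite{Guth}]\label{thm:guth}
Given $N$ real varieties of dimension $j<k$ in $\reals^k$, each defined by $O(1)$ polynomials of
bounded degree, and given $D\ge1$, there is a nonzero polynomial of degree at most $D$, each of
whose cells meets $O(N/D^{k-j})$ of the varieties.
\end{theorem}

\begin{theorem}[Barone and Basu \cite{BB}]\label{thm:bb}
Let $V\subset\reals^k$ be a real variety of dimension at most $j$, defined by polynomials of degree
at most $H$. If $\deg f\le D$ and $D\ge H$, then $V\setminus Z(f)$ has $O(H^{k-j}D^j)$ connected
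components.
\end{theorem}

\begin{theorem}[Cylindrical decomposition; see {\cite[Sections 5.1 and 11.1]{BPR}}]\label{thm:cad}
Given $O(1)$ polynomials of degree at most $D\ge 2$ in $k$ variables, there are a partition of
$\reals^k$ into finitely many \emph{pieces}, on each of which all these polynomials have constant
sign, and nonzero polynomials $h_j\in\reals[x_1,\dots,x_j]$, for $1\le j\le k$, such that:
\begin{itemize}
\item $\deg h_j=O(D^{C})$, where $C$ depends only on $k$;
\item the open pieces are the cells of $h_k$;
\item for every cell $K\subset\reals^j$ of $h_j$, the cylinder $K\times\reals^{k-j}$ is a union of
pieces, each homeomorphic to some $K\times(0,1)^i$ by a map that commutes with projection to $K$.
\end{itemize}
\end{theorem}

Here $h_j$ is the product of the nonzero polynomials that the construction uses at levels
$1,\dots,j$. We also need the following standard \emph{separation property}. Let $W$ be a smooth
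manifold homeomorphic to $\reals^j$, let $0$ be a regular value of a smooth function $F$ on $W$,
and let $\Sigma$ be a connected component of $F^{-1}(0)$. Then $W\setminus\Sigma$ has two components,
and near $\Sigma$ the function $F$ is positive on one and negative on the other.

The next two lemmas are needed only in Section~\ref{sec:inc}. In both of them, $P$ is a set of $m$
points, $\Sf$ is a family of $n$ hypersurfaces in $\reals^d$, and the incidence graph has no $K_{s,s}$.
We say that $Z(F)$ \emph{contains} a complex variety $V$ if $F$ vanishes on $V$. If $V$ has at least
$s$ points of $P$, then fewer than $s$ members of $\Sf$ contain it.

\begin{lemma}\label{lem:chain}
Let $V\subset\cplx^d$ be a variety of dimension at most $j$, whose irreducible components have total
degree $\Delta$. Then $O(\Delta n^j)$ points of $P\cap V$ lie on $s$ or more members of $\Sf$.
\end{lemma}
\begin{proof}
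We use induction on $j$; the case $j=0$ is clear. We may assume that $V$ is irreducible and has at least
$s$ points of $P$. Each point to be counted then lies on a member of $\Sf$ that does not contain $V$.
Such a member meets $V$ in a variety of dimension at most $j-1$ and, by B\'ezout's theorem, of degree
at most $E\Delta$. Sum the induction hypothesis over these at most $n$ varieties.
\end{proof}

The second lemma is a variant of the multilevel partitions in \cite{FPSSZ,MP}.

\begin{lemma}\label{lem:part}
For every $u\ge1$, one can partition $P$ into parts of size at most $u$, and discard $O(m)$ incidences,
so that the remaining incidences of each member of $\Sf$ involve
$O\big(1+(m/u)^{1-1/d+\eps}\big)$ parts. In particular, $I(P,\Sf)=O(m+nm^{1-1/d+\eps})$.
\end{lemma}
\begin{proof}
Put $\theta=1-1/d+\eps$. We treat sets of at most $xu$ points on an irreducible complex variety $V$ of
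dimension $j$ and bounded degree, by induction on $j$, and for fixed $V$ by recursion on $x\ge1$.
The case $j=0$ is trivial. If $x$ is bounded, split the points arbitrarily into $O(1)$ parts.

Otherwise there are at least $s$ points. Discard their incidences with the fewer than $s$
hypersurfaces that contain $V$. Let $D$ be a large constant. A generic real linear projection to
$\reals^j$ is injective on the points and dominant on $V$. Apply Theorem~\ref{thm:guth} to the projected
points and pull the polynomial back. This gives $f$ of degree at most $D$, not vanishing identically
on $V$, with $O(xu/D^j)$ points in each cell. Recurse in each cell. Distribute the points of $Z(f)$
among the $O_D(1)$ irreducible components of $V\cap\{f=0\}$, and apply the induction hypothesis there.

A hypersurface that does not contain $V$ meets $V$ within $O(D^{j-1})$ cells, by Theorem~\ref{thm:bb}.
So the largest number $T(x)$ of parts that it involves satisfies
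\[
T(x)\le C D^{j-1}\,T(Cx/D^j)+O_D(x^\theta),
\]
with $C$ independent of $D$. Since $j\theta>j-1$, a sufficiently large $D$ gives $T(x)=O(x^\theta)$.
Each point passes through at most $d+1$ different varieties, so it loses $O(1)$ incidences.
The last assertion is the case $u=1$.
\end{proof}

\section{Proof of Theorem~\ref{thm:cut}: The transversal case}\label{sec:trans}

Call $\Sf$ \emph{transversal} if any $d$ or fewer of its defining polynomials have linearly
independent gradients at each of their common real zeros. (Square-freeness plays no role in this
section.) A \emph{tuple} is an ordered list $\tau=(S_1,\dots,S_d)$ of distinct members of $\Sf$.
A quantity is \emph{moderate} if it is $O(\eta^{-C})$, with $C$ depending only on $d$.

\begin{proposition}\label{prop:trans}
If $\Sf$ is transversal, then there is a nonzero polynomial $g$ of moderate degree such that only
$O(\eta n^d)$ tuples form a lens that is not cut by $g$.
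\end{proposition}

We may assume that $n$ exceeds any prescribed moderate quantity, for otherwise the product of all the
defining polynomials will do.

For $1\le j\le d$, a \emph{$j$-stratum} is an intersection of $d-j$ members of $\Sf$, labelled by those
members. It is empty or a smooth $j$-dimensional manifold, and the only $d$-stratum is $\reals^d$.
We refer to $1$-strata as \emph{curves}. After a generic rotation, the projection of each $j$-stratum
to the first $j$ coordinates has finite fibers. Given a tuple and $J\subset[d]=\{1,\dots,d\}$, write
$S_J=\bigcap_{i\in J}S_i$ and $\Gamma_i=S_{[d]\setminus\{i\}}$. The points of $S_{[d]}$ are the
\emph{vertices} of the tuple; there are at most $E^d$ of them.

\paragraph{Lifting the curves.}
For a curve $\Gamma$, let $T_\Gamma(x)$ be the cross product of the gradients of its $d-1$ defining
polynomials. This is a nowhere vanishing tangent field on $\Gamma$. If another member $Z(F)$ of $\Sf$
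meets $\Gamma$ at $p$, then $\nabla F(p)\cdot T_\Gamma(p)\ne0$. Choose vectors $w_\Gamma\in\reals^d$ so
small that adding $w_\Gamma$ to $T_\Gamma$ preserves the signs of these finitely many numbers. We
also require that all the coordinates of all the $w_\Gamma$ be algebraically independent over the field
$\Bbbk$ generated by the coefficients of the defining polynomials and the coordinates of all vertices.
Define subsets of $\reals^{2d}$ by
\[
\widehat\Gamma=\{(x,T_\Gamma(x)+w_\Gamma)\mid x\in\Gamma\},\qquad
\widehat S=\{(x,v)\mid x\in S,\ \nabla F(x)\cdot v=0\}\quad\text{for } S=Z(F).
\]
They are varieties of bounded degree, of dimensions at most $1$ and $2d-2$, respectively.

By Theorem~\ref{thm:guth}, there is a polynomial $f$ on $\reals^{2d}$, of degree at most $1/\eta$, each
of whose cells meets $O(\eta^{2d-1}n^{d-1})$ of the lifted curves. By Theorem~\ref{thm:bb}, each
$\widehat S$ meets $O(\eta^{-(2d-2)})$ cells. Call a pair $(\Gamma,S)$ \emph{grazing} if some cell of $f$
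meets both $\widehat\Gamma$ and $\widehat S$. Then there are $O(\eta n^d)$ grazing pairs.

Apply Theorem~\ref{thm:cad} to $f$, and put
\[
g_0=h_d,\qquad q_\Gamma(x)=h_{2d}(x,T_\Gamma(x)+w_\Gamma).
\]
These polynomials have moderate degree. Call $\Gamma$ \emph{special} if it contains a vertex $p$ with
$g_0(p)\ne0$ and $q_\Gamma(p)=0$. There is an open piece above such a point $p$, so $h_{2d}(p,\cdot)$ is
not identically zero. Hence the coordinates of $w_\Gamma$ are algebraically dependent over the field
obtained by adjoining the coefficients of $h_{2d}$ to $\Bbbk$. If there are $M$ special curves and $h_{2d}$
has $L$ coefficients, comparing transcendence degrees over $\Bbbk$ gives $Md\le L+M(d-1)$. So $M\le L$
is moderate, and we may assume that $M\le\eta n$. Only $O(Mn)=O(\eta n^d)$ tuples then have a special
curve $\Gamma_i$.

\paragraph{A sequence of finer partitions.}
We construct $g_1,\dots,g_{2d}$, each a multiple of its predecessor. Suppose that $g_t$ is given.
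For each $j$-stratum $V$, apply Theorem~\ref{thm:cad} in $\reals^d$ to the defining polynomials of $V$,
to $g_t$, and also to $q_V$ if $V$ is a curve. Let $V^{(t)}$ be the subset of $V$ on which the resulting
polynomial $h_j(x_1,\dots,x_j)$ vanishes. As the projection of $V$ has finite fibers,
$\dim V^{(t)}\le j-1$, and every component of $V\setminus V^{(t)}$ is a piece that is a graph over a
cell of $h_j$. Such a component is homeomorphic to $\reals^j$, as are all $j$-dimensional pieces of a
cylindrical decomposition. On it $g_t$ has constant sign, and so does $q_V$ if $j=1$.

Let $H_t$ be a moderate upper bound on $E$, on $\deg g_t$, and on the degrees of all these polynomials
$h_j$. Put $D_t=H_t^d/\eta$. Apply Theorem~\ref{thm:guth} to $\Sf$ with parameter $D_t$, and let $g_{t+1}$
be $g_t$ times the resulting polynomial. Then $\deg g_{t+1}\le2D_t$, and
\begin{equation}\label{eq:cutting}
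\text{each cell of $g_{t+1}$ meets $O(n/D_t)$ members of $\Sf$.}
\end{equation}
We take $g=g_{2d}$, which has moderate degree.

A tuple is \emph{exceptional} if one of the following holds.
\begin{enumerate}
\item[(a)] For some $i$, the curve $\Gamma_i$ is special or the pair $(\Gamma_i,S_i)$ is grazing.
\item[(b)] For some $t<2d$ and $J\subsetneq[d]$, a cell of $g_{t+1}$ contains a vertex of the tuple and
meets $S_J^{(t)}$.
\end{enumerate}
To count tuples of type (b), fix $t$ and $J$, and put $j=d-|J|$. There are at most $n^{d-j}$ choices of
the members indexed by $J$. By Theorem~\ref{thm:bb}, there are then $O(H_t^dD_t^{j-1})$ choices of the
cell, and by \eqref{eq:cutting} there are $O((n/D_t)^j)$ choices of the other members. The product is
$O(\eta n^d)$. Altogether, $O(\eta n^d)$ tuples are exceptional.

Consider a non-exceptional tuple and a vertex $p$ of it with $g(p)\ne0$. For $J\subsetneq[d]$, let
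$U^t_J(p)$ be the component of $S_J\setminus Z(g_t)$ that contains $p$. For $t<2d$, let $W^t_J(p)$ be the
component of $S_J\setminus S_J^{(t)}$ that contains $p$. The failure of (b), and the constancy of the
sign of $g_t$ on $W_J^t(p)$, give
\begin{equation}\label{eq:nest}
U^{t+1}_J(p)\subset W^t_J(p)\subset U^t_J(p),\qquad W^t_J(p)\cong\reals^{d-|J|}.
\end{equation}
In particular, if $|J|=d-1$ and $t\ge1$, then $U^t_J(p)$ is an open arc.

\begin{lemma}\label{lem:once}
Let $p$ be a vertex of a non-exceptional tuple, with $g(p)\ne0$. For each $i\in[d]$,
\[
U^1_{[d]\setminus\{i\}}(p)\cap U^1_{\{i\}}(p)=\{p\}.
\]
\end{lemma}
\begin{proof}
Write $\Gamma=\Gamma_i$, $S_i=Z(F)$, and $\gamma=U^1_{[d]\setminus\{i\}}(p)$. By \eqref{eq:nest}, both
sets in the statement lie in $W=W^0_\emptyset(p)\cong\reals^d$. Let $\Sigma$ be the component of
$S_i\cap W$ that contains $p$; it contains $U^1_{\{i\}}(p)$. Suppose that the finite set
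$\gamma\cap\Sigma$ has a point other than $p$, and let $p^*$ be one that is adjacent to $p$ along $\gamma$.
By the separation property, the two crossings are in opposite directions. Hence
$\nabla F\cdot(T_\Gamma+w_\Gamma)$ has opposite signs at $p$ and at $p^*$.

Since $\Gamma$ is not special, $q_\Gamma(p)\ne0$. As $\gamma\subset W^0_{[d]\setminus\{i\}}(p)$, it follows
that $q_\Gamma$ has no zero on $\gamma$. So the lift of $\gamma$ lies in a single open piece $\sigma$ of the
decomposition of $\reals^{2d}$, and $\sigma$ lies in a cell of $f$. Moreover, $\sigma\cong K\times(0,1)^d$,
where $K$ is the cell of $g_0$ that contains $W$.

Take a path from $p$ to $p^*$ in $\Sigma$. By the product structure, it lifts to a path $(x,v)$ in $\sigma$
that joins the points of $\widehat\Gamma$ above $p$ and $p^*$. Along this path $x\in S_i$, and
$\nabla F(x)\cdot v$ changes sign. Therefore $\sigma$ meets $\widehat S_i$, and $(\Gamma,S_i)$ is grazing,
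a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:trans}]
Let $\B_1$ be the set of non-exceptional tuples that form a lens not cut by $g$. For each $\tau\in\B_1$
fix such a lens, with vertices $p_\tau\ne p'_\tau$. Thus
\begin{equation}\label{eq:linked}
p'_\tau\in U^{2d}_{\{i\}}(p_\tau)\qquad\text{for every } i\in[d].
\end{equation}
Put $t_j=2d-2(j-1)$. We construct $\B_1\supset\B_2\supset\dots\supset\B_{d-1}$, with
$|\B_j\setminus\B_{j+1}|=O(\eta n^d)$, such that
\begin{equation}\label{eq:ind}
p'_\tau\in U^{t_j}_{[j]}(p_\tau)\qquad\text{for every }\tau\in\B_j .
\end{equation}
This suffices. Indeed, \eqref{eq:ind} for $j=d-1$ and \eqref{eq:linked} for $i=d$ together contradict
Lemma~\ref{lem:once}. So $\B_{d-1}$ is empty, and $|\B_1|=O(\eta n^d)$.

For $j=1$, \eqref{eq:ind} is part of \eqref{eq:linked}. Suppose that it holds for some $j\le d-2$, and put
$t=t_j$ and $i=j+1$. Place two tuples of $\B_j$ in the same \emph{group} if they agree in all positions
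other than the $i$th, and determine the same two arcs
\[
\gamma=U^{t-1}_{[d]\setminus\{i\}}(p_\tau),\qquad \gamma'=U^{t-1}_{[d]\setminus\{i\}}(p'_\tau)
\]
of their common curve $\Gamma_i$. By Theorem~\ref{thm:bb}, there are $O(n^{d-1}H_{t-1}^2)$ groups.

In each group choose tuples $\tau^-$ and $\tau^+$ whose points $p_{\tau^-}$ and $p_{\tau^+}$ come first and
last along $\gamma$. Remove from the group every tuple whose $i$th member meets the cell of $g_t$ that
contains $p_{\tau^-}$ or the one that contains $p_{\tau^+}$. By \eqref{eq:cutting}, the total number of
removed tuples is
\[
O\big(n^{d-1}H_{t-1}^2\cdot n/D_{t-1}\big)=O(\eta n^d).
\]
Let $\B_{j+1}$ consist of the tuples that remain.

Let $\tau\in\B_{j+1}$, and write $p=p_\tau$ and $p'=p'_\tau$. Then $p$ lies strictly between $p_{\tau^-}$ and
$p_{\tau^+}$ on $\gamma$. All the tuples in its group have the same stratum $S_{[j]}$, which contains
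$\gamma$ and $\gamma'$. By \eqref{eq:ind} there are paths $\pi^\pm$ in $S_{[j]}\setminus Z(g_t)$ from
$p_{\tau^\pm}$ to $p'_{\tau^\pm}$. They avoid the $i$th member $S_i$ of $\tau$, because $\tau$ was not removed.
The set $\gamma\cup\pi^+\cup\gamma'\cup\pi^-$ is connected, contains $p$, and avoids $Z(g_{t-1})$. By
\eqref{eq:nest} it lies in $W=W^{t-2}_{[j]}(p)\cong\reals^{d-j}$.

Let $\Sigma$ be the component of $S_i\cap W$ that contains $p$. By \eqref{eq:nest} and \eqref{eq:linked},
\[
\Sigma\subset U^{t-2}_{[j+1]}(p)\subset U^1_{\{i\}}(p)=U^1_{\{i\}}(p').
\]
Lemma~\ref{lem:once}, applied at $p$, shows that $\gamma$ meets $\Sigma$ only at $p$, where the crossing is
transversal. So $\Sigma$ separates $p_{\tau^-}$ from $p_{\tau^+}$ in $W$. Since $\pi^\pm$ avoid $\Sigma$, it
also separates $p'_{\tau^-}$ from $p'_{\tau^+}$, and hence it meets $\gamma'$. By Lemma~\ref{lem:once},
applied at $p'$, the meeting point can only be $p'$. Thus $p'\in U^{t-2}_{[j+1]}(p)$, which is
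\eqref{eq:ind} for $j+1$.
\end{proof}

\section{Proof of Theorem~\ref{thm:cut}: Reduction to the transversal case}\label{sec:general}

Let $F_1,\dots,F_n$ define the members of $\Sf$. By Sard's theorem, for almost every vector
$\rho=(\rho_1,\dots,\rho_n)$ of positive numbers, the $2n$ level sets $\{F_i=\pm\rho_i\}$ form a
transversal family $\Sf_\rho$. Let $g_\rho$ be the polynomial that Proposition~\ref{prop:trans} gives for
$\Sf_\rho$, scaled so that its coefficient vector has unit length. Along a suitable sequence $\rho\to0$,
these polynomials converge to a nonzero polynomial $g$ of moderate degree.

Only finitely many points are isolated in the intersection of some $d$ members of $\Sf$. Choose pairwise
disjoint closed balls $B_p$ centered at these points, so small that $p$ is the only point of $B_p$ in each
intersection in which it is isolated. For each tuple and each pair of vertices that belong to a lens not cut
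by $g$, fix one such lens. This gives finitely many compact paths. For all sufficiently small $\rho$ in our
sequence, $g_\rho$ has no zero in a fixed neighborhood of these paths.

Fix $\rho$ small enough for this and for the finitely many requirements below. Let $X$ be the set of points
$p$ for which $B_p$ contains
\begin{enumerate}
\item[(i)] a whole connected component of an intersection of fewer than $d$ members of $\Sf_\rho$, or
\item[(ii)] a vertex of a lens of $\Sf_\rho$ that is not cut by $g_\rho$.
\end{enumerate}
The balls are disjoint, so $|X|=O(n^{d-1}+\eta n^d)$. This is $O(\eta n^d)$ unless $n\le1/\eta$, in which case
the theorem holds with $g=F_1\cdots F_n$ and $X=\emptyset$.

Suppose that one of the fixed lenses, formed say by $Z(F_1),\dots,Z(F_d)$, has both vertices $p,p'$ outside
$X$. Consider the compact set
\[
\Omega_p=\{x\in B_p\mid |F_i(x)|\le\rho_i \text{ for } i\in[d]\}.
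\]
It shrinks to $p$ as $\rho\to0$, so it avoids the boundary of $B_p$. A \emph{corner} of $\Omega_p$ is a point
at which all $d$ inequalities are tight, and its \emph{pattern} is the vector of signs of $F_1,\dots,F_d$ there.

There is at least one corner. To see this, take a point of $\Omega_p$ at which the largest number of the
inequalities are tight. If that number were less than $d$, the component through this point of the intersection
of the corresponding level sets could not leave $\Omega_p$. Then (i) would hold.

No two corners have the same pattern. Indeed, $p$ is a regular point of each $F_i$, so two such corners could be
joined near $p$ within each of their $d$ common level sets. Then (ii) would hold.

Now start from a corner, and keep all the equalities except the $i$th. By transversality, they define in
$\Omega_p$ a compact one-dimensional manifold whose boundary points are corners. The arc that starts at our
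corner therefore ends at another corner, and the pattern of that corner differs exactly in position $i$.
Hence all $2^d$ patterns occur in $\Omega_p$, and likewise in $\Omega_{p'}$.

Take the corners $v\in\Omega_p$ and $v'\in\Omega_{p'}$ with the all-positive pattern. The $i$th path of our lens
consists of regular points, so the gradient flow of $F_i$ moves it to a nearby path in $\{F_i=\rho_i\}$. The ends
of the new path can be joined to $v$ and $v'$ within this level set, near $p$ and $p'$. Thus $v$ and $v'$ are the
vertices of a lens of $\Sf_\rho$ that is not cut by $g_\rho$. So (ii) holds after all. This contradiction proves
Theorem~\ref{thm:cut}. \qed

\section{Incidence bounds for hypersurfaces and algebraic graphs}\label{sec:inc}

Throughout this section, $\alpha=\frac{2d-2}{2d-1}$ and $\beta=\frac{d}{2d-1}$. Note that $d\alpha+\beta=d$.

\subsection{Point-hypersurface incidences}

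\begin{proof}[Proof of Theorem~\ref{thm:inc}]
Points that lie on fewer than $s$ hypersurfaces contribute $O(m)$ incidences, and we delete them. By
Lemma~\ref{lem:chain} we may then assume that $1\le m=O(n^d)$.

Put $D=n^{1/2}$ and $\eta=n^{-1/(2b)}$, and take $g$ and $X$ from Theorem~\ref{thm:cut}. Multiplying $g$ by a
polynomial from Theorem~\ref{thm:guth}, we may assume that $\deg g=O(D)$ and that each cell of $g$ contains
$O(m/D^d)$ points of $P$. Let $P_0$ be the set of points of $P$ that lie
\begin{itemize}
\item in $X$ or in $Z(g)$, or
\item at a non-regular point of a member of $\Sf$, or
\item on an irreducible component, having fewer than $s$ points of $P$, of the complex intersection of at most
$d-1$ members of $\Sf$.
\end{itemize}
By Lemma~\ref{lem:chain}, there are $O(\eta n^d+Dn^{d-1})$ points of the first kind. For square-free $F$, the
complex variety $\{F=0,\ \nabla F=0\}$ has dimension at most $d-2$, so the same lemma gives $O(n^{d-1})$ points of
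the second kind. There are $O(n^{d-1})$ points of the third kind, by B\'ezout's theorem. Thus
$|P_0|=O(n^{d-1/(2b)})$. By the last assertion of Lemma~\ref{lem:part}, used with a sufficiently small $\eps$,
\[
I(P_0,\Sf)=O(n^{d-c}),\qquad\text{where } c=1/(5b).
\]

A \emph{sheet} of $Z(F)\in\Sf$ is a connected component of $Z(F)\setminus Z(g\,|\nabla F|^2)$. By
Theorem~\ref{thm:bb}, each hypersurface has $O(D^{d-1})$ sheets. Each sheet is path connected and lies in one cell
of $g$, and every incidence with $P\setminus P_0$ takes place on a sheet.

We claim that two points $p\ne p'$ of $P\setminus P_0$ lie on fewer than $sE^d$ common sheets. Suppose not; these
sheets belong to different members of $\Sf$. Among these members we choose $S_1,\dots,S_d$ in turn, so that each
irreducible component through $p$ or $p'$ of the complex intersection of $S_1,\dots,S_j$ has dimension $d-j$.
Any $S_1$ will do. For $1\le j<d$ there are at most $E^j$ such components. Each has at least $s$ points of $P$,
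because $p,p'\notin P_0$, so each is contained in fewer than $s$ members of $\Sf$. Hence we can choose $S_{j+1}$
containing none of them. In the end, $p$ and $p'$ are isolated in $S_1\cap\dots\cap S_d$. Together with paths in
the common sheets, they form a lens that is not cut by $g$ and has no vertex in $X$. This contradicts
Theorem~\ref{thm:cut}.

Fix $u\ge1$, and apply Lemma~\ref{lem:part} to the points of $P\setminus P_0$ in each cell separately. This discards
$O(m)$ incidences. Divide the other incidences into classes according to their sheet and their part. The number of
classes is
\[
O\Big(nD^{d-1}\big(1+(m/(D^du))^{1-1/d+\eps}\big)\Big)=O\big(nD^{d-1}+m^\eps n(m/u)^{1-1/d}\big).
\]
A class of size $y$ satisfies $y\le1+\binom y2$. At most $mu$ pairs of points lie in a common part, and by the
claim each pair occurs in $O(1)$ classes. Therefore
\begin{equation}\label{eq:pairs}
I(P\setminus P_0,\Sf)=O\big(nD^{d-1}+m^\eps n(m/u)^{1-1/d}+mu\big).
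\end{equation}
Here $nD^{d-1}=n^{(d+1)/2}\le n^{d-c}$. Taking $u=\lceil(n^d/m)^{1/(2d-1)}\rceil$ makes the other two terms
$O(m^{\alpha+\eps}n^\beta)$.
\end{proof}

\subsection{Algebraic graphs}

As in the planar arguments of \cite{ArS,SZ}, we spread the gain over all values of $m$ by partitioning the
parameter space.

\begin{proof}[Proof of Theorem~\ref{thm:zar}]
By symmetry we may assume that $e\ge3$. We may also assume that $m,n\ge s$ and $B\ge m+n$, since otherwise the
assertion is trivial or follows from \cite{FPSSZ}. Fewer than $s$ points $q$ have $\Phi(\cdot,q)\equiv0$, and
likewise for the points $p$. They account for $O(m+n)$ edges, and we ignore them. Every other vertex defines a
hypersurface in the opposite space.

Let $1\le R\le n$. Apply Lemma~\ref{lem:part} to $Q\subset\reals^e$, with $u=n/R$, discarding $O(n)$ edges. By merging
small parts, we may assume that there are $O(R)$ parts. If $m_i$ points of $P$ have a remaining edge to the $i$th
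part, then $\sum m_i=O(mR^{1-1/e+\eps})$. Apply Theorem~\ref{thm:inc} to each part and use H\"older's inequality.
The number of edges is then
\begin{equation}\label{eq:R}
O\Big((mn)^\eps\big(R^{\kappa}m^\alpha n^\beta+R\,(n/R)^{d-c}+R^{1-1/e}m\big)+n\Big),
\end{equation}
where
\[
\kappa=1-\frac\alpha e-\beta=\frac{(d-1)(e-2)}{(2d-1)e}>0 .
\]

Let $R_0=(n^d/m)^{e/(de-1)}$ and $u_0=n/R_0$. Then
\[
B=R_0^\kappa m^\alpha n^\beta=R_0u_0^d=R_0^{1-1/e}m,
\]
so $R_0=(B/m)^{e/(e-1)}$ and $u_0=(B/n)^{1/(d-1)}$. Put $y=(B/(m+n))^{c/(d(d-1))}$. We have $1\le y\le R_0\le n$
and $y^d\le u_0^c$. For $R=R_0/y$, the three terms in \eqref{eq:R} are at most
\[
By^{-\kappa},\qquad By^{d-1}u_0^{-c}\le By^{-1},\qquad By^{-(1-1/e)} .
\]
The first is the largest. This proves the theorem with $\delta=\kappa c/(d(d-1))$, and hence also with the smaller
value $\delta=c/(6d^2)$.
\end{proof}

\subsection{Hyperplanes, and the lower bound}\label{sec:planes}

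Edelsbrunner, Guibas and Sharir~\cite{EGS} obtained the exponents of $m^{4/5}n^{3/5}$ for planes no three of which
share a line. The next result shows that for $m\ge n^{7/4}$ it is enough to exclude some $K_{s,s}$.

\begin{theorem}\label{thm:planes}
For hyperplanes, Theorem~\ref{thm:inc} holds with $c=1$. Consequently, $m$ points and $n$ planes in $\reals^3$ with
no $K_{s,s}$ in their incidence graph have
\[
O\big((mn)^\eps\,(m^{4/5}n^{3/5}+m^{12/17}n^{13/17}+m+n)\big)
\]
incidences.
\end{theorem}
\begin{proof}
As before, assume that $m=O(n^d)$. Whenever at most $d-1$ of the hyperplanes meet in a flat with fewer than $s$
points of $P$, delete the incidences between those points and those hyperplanes. This removes $O(n^{d-1})$
incidences. Suppose that two points still have $s$ common hyperplanes. These meet in a flat of positive dimension,
which has fewer than $s$ points of $P$ and is the intersection of at most $d-1$ of them. Then some of the
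incidences in question were deleted, a contradiction. So the count that led to \eqref{eq:pairs} applies, with
$D=1$ and with whole hyperplanes as sheets. This proves the first assertion.

For the second, rotate so that no plane is vertical, and use \eqref{eq:R} with $d=e=3$ and $c=1$. Its three terms are
$R^{2/15}m^{4/5}n^{3/5}$, $n^2/R$ and $R^{2/3}m$. Take $R=1$ if $m\ge n^{7/4}$, and $R=n^{21/17}/m^{12/17}$ if
$n^{1/3}\le m<n^{7/4}$. If $m<n^{1/3}$, take $R=n$; all three terms are then at most $n$.
\end{proof}

For the lower bound we use a grid construction of a familiar kind (compare \cite{BK,Sh}). Let $\ell$ be a prime,
and let $A\subset[\ell]^{d-1}$ consist of the $\ell$ vectors $(t,t^2,\dots,t^{d-1})$, reduced modulo $\ell$. By the
Vandermonde determinant, no hyperplane of $\reals^{d-1}$ contains $d$ points of $A$. Take the points of
$[N]^{d-1}\times[d\ell N]$, and the hyperplanes $z=a\cdot x+a_0$ with $a\in A$ and $a_0\in[\ell N]$. Two points lie on
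at most $d-1$ common hyperplanes. We have $m=d\ell N^d$ and $n=\ell^2N$, and the number of incidences is
\[
\ell^2N^d=\Theta(m^\alpha n^\beta).
\]
Up to constant factors, this covers all $n^{1/2}\le m\le n^d$. For larger $m$ it is trivial to obtain $m$
incidences. When $m\ge n^{d-c}$ we have $m^\alpha n^\beta\ge n^{d-c}$, which justifies Remark~1.

\section{Discussion}

\subparagraph*{The exponents.}
The value of $b$ in Theorem~\ref{thm:cut} comes from $2d+1$ successive rounds of cylindrical decomposition. It is
effective but large, so $c$ and $\delta$ are small. In particular, we do not improve the known exponents for circles
in the plane~\cite{CZ} or for unit distances in $\reals^3$~\cite{Zahl}. It is natural to ask whether
Theorem~\ref{thm:inc} holds for every $c<1/2$ in all dimensions, as it does in the plane by \cite{SZ}. For $n$ points
and $n$ planes in $\reals^3$, and $s\ge3$, Section~\ref{sec:planes} places the true exponent between $7/5$ and $25/17$.

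\subparagraph*{Other settings.}
The bound of \cite{FPSSZ} also covers graphs defined by polynomial inequalities. Our proof needs hypersurfaces that
pass exactly through both vertices of a lens, and we claim nothing for such graphs. The proof also relies twice on
the fact that a real hypersurface separates its ambient space. An extension to complex hypersurfaces would need a
substitute for that fact.

\end{document}
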